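# Milnor's non-local-connectivity conjecture for hyperbolic components of polynomials

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $H$ be a bounded hyperbolic component in the space of monic centered polynomials of degree $d\ge3$, whose maps have fewer than $d-1$ attracting cycles in $\mathbb C$. We prove that neither $\overline H$ nor $\partial H$ is locally connected, as Milnor conjectured in 2014. Local connectivity fails on a set of Hausdorff dimension at least $2d-4$. It also fails for the hyperbolic component of rational maps that contains $H$.

## 1. Introduction

Let $\mathcal P_d\cong\mathbb C^{d-1}$ be the space of monic centered polynomials of degree $d$, and let $\mathrm{Rat}_d$ be the space of rational maps of degree $d$. A hyperbolic component $H\subset\mathcal P_d$ is *bounded* if it lies in the connectedness locus. It is of *disjoint type* if its maps have $d-1$ attracting cycles in $\mathbb C$.

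Milnor showed that in the disjoint case $\overline H$ and $\partial H$ are semi-algebraic, hence locally connected. His **Non Local Connectivity Conjecture** [M3] states that in all other cases $\overline H$ and $\partial H$ are not locally connected.

**Previous results.**

- Lavaurs [La] proved that the cubic connectedness locus is not locally connected.
- Milnor [M4] proved non-local connectivity for the closure of a model, the "universal capture component". It consists of the pairs $(c,z)$ with $c$ in the main cardioid and $z\in\operatorname{int}K(z^2+c)$; see the account in [W, §1]. The straightening map that relates this model to cubic polynomials is discontinuous [I].
- Y. Wang [W] proved that the bundle of filled Julia sets over the Mandelbrot set is not locally connected.
- Luo [Lu] proved that for $d\ge4$ the closure of the component containing $z^d$ is not a manifold with boundary. He records its non-local connectivity as conjectural for $d\ge3$.
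- Gao, X. Wang and Y. Wang [GWW] proved that, for every $H$ of non-disjoint type, the points at which $\partial H$ *is* locally connected have Hausdorff dimension $2d-2$.
- In certain subvarieties defined by periodic critical relations, boundaries of capture components are spheres [CWY].

To my knowledge, the conjecture has remained open even for the component containing $z^3$. We prove it for all components in all degrees, in a stronger form.

**Theorem.** *Let $d\ge 3$ and let $H\subset\mathcal P_d$ be a bounded hyperbolic component that is not of disjoint type. Let $H_{\rm rat}$ be the hyperbolic component of $\mathrm{Rat}_d$ containing $H$. There is a set $S\subset\partial H$ of Hausdorff dimension at least $2d-4$ such that none of*
$$\overline H,\qquad \partial H,\qquad \overline{H_{\rm rat}},\qquad \partial H_{\rm rat}$$
*is locally connected at any point of $S$.*

Combined with Milnor's theorem, this shows that the closure, or the boundary, of a bounded hyperbolic component is locally connected if and only if the component is of disjoint type.

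**Method.** We start from the idea of Zhang's paper [Z]. If a Lavaurs map of phase $\tau$ sends a critical point out of the filled Julia set, then nearby parameters of that phase leave the connectedness locus. If the perturbed cycle is non-repelling, then $\operatorname{Im}\tau\ge0$. Zhang fixes the phase and varies the parabolic map. We fix the map and vary the phase.

We construct a Jordan curve in the phase plane, each point of which is either escaping or has $\operatorname{Im}\tau<0$. Its escaping part comes from a spiralling external ray. The curve produces a sequence of walls that $\overline H$ cannot cross near the parabolic map. We then move one critical orbit along a path in an attracting basin of the horn map, and so show that $H$ has points behind these walls.

The use of the phase to disprove local connectivity goes back to Lavaurs and, for hyperbolic components, to Milnor's lectures. As I recall them, those lectures also single out a map with a critical point landing on the parabolic point, as we do in §3. The theorem is an analogue of Bromberg's theorem on punctured torus groups [B].

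## 2. Standard tools

We write $K(f)$ and $J(f)$ for the filled Julia set and the Julia set, and put $\omega=e^{2\pi i/3}$. Critical points are counted with multiplicity. For polynomials we mean the finite ones.

**(A)** [M1, §§8–11] Every attracting cycle attracts a critical point. An attracting cycle with nonzero multiplier, and each cycle of parabolic petals, has a critical point with infinite orbit in its immediate basin. If all critical orbits converge to attracting or parabolic cycles, there are no other non-repelling cycles.

**(B)** [M1, §18] If $K(f)$ is connected, each repelling periodic point is the landing point of a finite, nonzero number of external rays.

**(C)** [DH, Exposés IX, X] Suppose every critical orbit of a polynomial is finite or converges to a parabolic cycle. Then its bounded Fatou components are Jordan domains. A return map of degree two on an immediate parabolic basin is conformally conjugate to $(3z^2+1)/(z^2+3)$ on $\mathbb D$. The Julia set of this Blaschke product is $\partial\mathbb D$.

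**(D)** [M2, Theorem 5.1] Index by $s$ the critical Fatou components of a map in $H$. Let $\sigma(s)$ be the next critical component on the orbit of $s$, and let $d_s$ be the degree of the passage from $s$ to $\sigma(s)$. Take Blaschke products $b_s$ of degree $d_s$ fixing $0$ and $1$, with $b_s=z^{d_s}$ when $s$ is not periodic. Then for some $f\in H$ the system of passage maps is conformally conjugate to $(b_s)$.

**(E)** (Local structure of finite maps; see [C].) Let $\Pi$ be a holomorphic map from a complex $n$-manifold to $\mathbb C^n$, and let $o$ be isolated in its fibre. Then $o$ has arbitrarily small neighbourhoods $U$ such that $\Pi:U\to U'$ is proper, open, and onto a polydisc centered at $\Pi(o)$. Any function $\beta$ holomorphic near $\overline U$ satisfies
$$|\beta-\beta(o)|\le C\|\Pi-\Pi(o)\|^{a}\quad\text{on }U,$$
for some $C,a>0$.

From now on $H$ is as in the Theorem.

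## 3. A parabolic map on $\partial H$

Some attracting cycle of the maps in $H$ attracts at least two critical points. Call it the distinguished cycle, and let $p$ be its period.

**Lemma 1.** *There are $f_1\in H$, a point $x$ of its distinguished cycle, a labelling $c_1,\dots,c_{d-1}$ of its critical points, and a partition $\{2,\dots,d-1\}=I\sqcup I'$ with $2\in I$, with the following properties. The multiplier of $x$ is nonzero, and*
$$f_1^{k_i}(c_i)=x\quad(i\in I),\qquad f_1^{k_i}(c_i)=c_{j(i)}\quad(i\in I'),$$
*for suitable $k_i\ge1$ and $j(i)\in I'$.*

*Proof.* Let $e_1,\dots,e_n$ be the degrees of the critical components along the distinguished cycle, in cyclic order. Let $\mu_a$ be the automorphism of $\mathbb D$ with $\mu_a(a)=0$ and $\mu_a(1)=1$.

For $a_j\ne0$ put $b_j(z)=z\,\mu_{a_j}(z)^{e_j-1}$. In $\mathbb D$ this map has $e_j-2$ critical points at $a_j$, and one further critical point, whose critical value is nonzero. Choose $a_1\ne0$ arbitrarily. For $j<n$, let $a_{j+1}$ be the nonzero critical value of $b_j$. On all other critical components use $z^{d_s}$.

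Every critical point of this system, except one critical point of $b_n$, eventually lands on $0$. Also $\prod b_j'(0)\ne0$, while all other cycles are superattracting. Apply (D). The set $I$ is nonempty because the distinguished cycle attracts at least two critical points. ∎

Let $\mathcal X$ be the affine algebraic set of marked maps
$$\hat f=(f,c_1,\dots,c_{d-1},x),\qquad f\in\mathcal P_d,\quad f'=d\prod(z-c_i),\quad f^p(x)=x.$$
Put $\lambda=(f^p)'(x)$. Where $\lambda\ne1$, the set $\mathcal X$ is a manifold of dimension $d-1$, and the exact period of $x$ is locally constant. We say that $\hat f$ is *in $H$* if $f\in H$. Define $\Pi=(\lambda,r)=(\lambda,r_2,\dots,r_{d-1})$ by
$$r_i=f^{k_i}(c_i)-x\quad(i\in I),\qquad r_i=f^{k_i}(c_i)-c_{j(i)}\quad(i\in I').$$

Suppose $r=0$. Then $c_2,\dots,c_{d-1}$ have finite orbits, and those indexed by $I'$ land on superattracting cycles. If $0<|\lambda|<1$ or $\lambda=\omega$, then (A) forces $c_1$ to converge to the cycle of $x$. Hence $f$ lies in the connectedness locus, which is compact. Moreover,
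$$r=0,\quad 0<|\lambda|<1\quad\Longrightarrow\quad f\text{ is hyperbolic}.\tag{1}$$
The fibres $\Pi^{-1}(\lambda,0)$ with $0<|\lambda|<1$ or $\lambda=\omega$ are therefore bounded algebraic sets, hence finite. So (E) applies at their points.

**Lemma 2.** *There is a point $\hat f_*\in\Pi^{-1}(\omega,0)$ that is a limit of marked maps in $H$ with $r=0$ and $|\lambda|<1$. Its periodic point $x_*$ has exact period $p$ and exactly three attracting directions.*

*Proof.* Consider the marked maps in $H$ with $r=0$, $0<|\lambda|<1$, and $x$ of exact period $p$. The set of their multipliers is nonempty by Lemma 1 and open by (E). It is closed in $\mathbb D\setminus\{0\}$ by compactness and (1), since a hyperbolic limit of maps in $H$ lies in $H$. So it is all of $\mathbb D\setminus\{0\}$.

Let $\lambda\to\omega$ and take a limit point $\hat f_*$. Only $c_1$ has an infinite orbit under $f_*$, so there is only one cycle of petals. ∎

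## 4. Parabolic implosion at $x_*$

This section is a version of the theory of Douady, Lavaurs and Shishikura [La, S1, S2]. We prove the perturbative statement because we need it with an exact normalization of the phase and with a varying limit map.

### 4.1 Fatou coordinates

Let $\mathcal N$ be a small neighbourhood of $f_*$ in $\mathrm{Rat}_d$. The periodic point $x(f)$ and its multiplier $\lambda(f)$ are holomorphic on $\mathcal N$. Write $g=f^p$.

Removing non-resonant terms and rescaling gives a coordinate $z$ centered at $x(f)$, holomorphic in $f$, in which
$$g(z)=\lambda z\big(1-z^3/3+bz^6+O(z^9)\big).$$
We identify points near $x(f)$ with their coordinates. In the variable $Z=z^{-3}$,
$$Z\circ g=\lambda^{-3}\big(Z+1+\beta/Z+O(|Z|^{-2})\big),\tag{2}$$
where $\beta=\beta(f)$ is holomorphic and the error is uniform on $\mathcal N$.

Let $\log$ be the branch with argument in $(-\pi/2,3\pi/2)$, and let $\operatorname{Log}$ be the principal branch. Put
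$$\zeta(Z)=e^{-\frac13\log Z},\qquad \ell_f(Z)=Z-\beta(f)\log Z.$$
For a large constant $R_0$, put
$$S^+=\{|Z|\ge R_0,\ -\tfrac\pi4\le\arg Z\le\tfrac{3\pi}4\},\qquad S^-=\{|Z|\ge R_0,\ \tfrac\pi4\le\arg Z\le\tfrac{5\pi}4\}.$$

Let $\mathcal Q=\{f\in\mathcal N\cap\mathcal P_d:\lambda(f)=\omega\}$. For $f\in\mathcal Q$, let $\mathcal B_f$ be the open set of points whose $g^3$-orbit converges to $x(f)$ along the direction $\arg z=0$. The classical construction of Fatou coordinates ([M1, §10], [S2]) gives the following.

- We have $\zeta(S^+)\subset\mathcal B_f$. There is a holomorphic $\phi_f:\mathcal B_f\to\mathbb C$ with $\phi_f\circ g^3=\phi_f+3$ and $\phi_f(\zeta(Z))=\ell_f(Z)+o(1)$ as $Z\to\infty$ in $S^+$.
- There are a univalent map $\Phi_f=\ell_f+o(1)$ on $S^-$ and an entire function $\psi_f$ with $\psi_f\circ\Phi_f=\zeta$ and $\psi_f(w+3)=g^3(\psi_f(w))$.
- These estimates are uniform in $f\in\mathcal Q$. The set $\{(f,q):q\in\mathcal B_f\}$ is open in $\mathcal Q\times\mathbb C$. Both $\phi_f(q)$ and $\psi_f(w)$ are jointly continuous.

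The *horn map* $h_f=\phi_f\circ\psi_f$ is defined on $\psi_f^{-1}(\mathcal B_f)$, which contains an upper half-plane. It satisfies
$$h_f(w+3)=h_f(w)+3,\qquad h_f(w)=w+o(1)\quad(\operatorname{Im}w\to+\infty).\tag{3}$$

### 4.2 Perturbation

For $f\in\mathcal N$ with $\lambda\neq\omega$, put
$$\varepsilon=3\operatorname{Log}(\lambda/\omega),\qquad T=T(f)=2\pi i/\varepsilon.$$
Then $|\lambda|\le1$ if and only if $\operatorname{Im}T\le0$.

Let $f_n\in\mathcal N$ and $f\in\mathcal Q$. We say that *$f_n\to f$ with phase $\tau$* if $f_n\to f$ and there are integers $N_n\to+\infty$ with $N_n\equiv2\pmod 3$ and $N_n-T(f_n)\to\tau$. Write $g_n=f_n^p$ and
$$\Sigma_M=\{\zeta(Z):|Z|\ge M,\ \pi/4\le\arg Z\le3\pi/4\}.$$

**Proposition 3.**

(a) *If $f_n\to f$ with phase $\tau$ and $q_n\to q\in\mathcal B_f$, then $g_n^{N_n}(q_n)\to\psi_f(\phi_f(q)+\tau)$.*

(b) *For each $\tau$ with $\operatorname{Im}\tau>0$ there is $M\ge R_0$ with the following property. Whenever $f_n\to f$ with phase $\tau$, the whole set $\Sigma_M$ is attracted to $x(f_n)$ for all large $n$.*

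*Proof.* We drop the index $n$ from $\varepsilon,T,N$. Constants are uniform on $\mathcal N$.

**An approximate Fatou coordinate.** Put $Z_\varepsilon=1/(e^\varepsilon-1)$, and define $V\in\mathbb C/T\mathbb Z$ by
$$Z=Z_\varepsilon(1-e^{-\varepsilon V}).$$
Set
$$\|V\|=\operatorname{dist}(V,T\mathbb Z),\qquad \operatorname{ht}V=-\operatorname{Re}(\varepsilon V)/|\varepsilon|,$$
$$G(R,\theta)=\{V:\|V\|>R,\ \operatorname{ht}V>-\theta\|V\|\}.$$
Both $\|\cdot\|$ and $\operatorname{ht}$ are 1-Lipschitz, and $\operatorname{ht}(V+1)=\operatorname{ht}V-\operatorname{Im}T/|T|$. On $G(R,\frac12)$ define
$$Q(V)=\operatorname{Log}(1-e^{\varepsilon V})+\operatorname{Log}(-1/\varepsilon)+e^{\varepsilon V}-1,\qquad W=V-\beta Q(V).$$
Then $Q'(V)=\varepsilon e^{2\varepsilon V}/(e^{\varepsilon V}-1)$.

On $G(R,\frac12)$, the representative of $\xi=\varepsilon V$ with $|\operatorname{Im}\xi|\le\pi$ satisfies $|\xi|=|\varepsilon|\|V\|$ and $\operatorname{Re}\xi<|\xi|/2$. In particular $\operatorname{Re}\xi<\pi/\sqrt3$. On this set of $\xi$ we have $|1-e^{-\xi}|\ge c|\xi|$ and $|1-e^\xi|\asymp\min(|\xi|,1)$. Therefore
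$$|Z|\ge c\|V\|,\qquad Q=O(\log\|V\|),\qquad Q'=O(\|V\|^{-1}),\qquad Q''=O(\|V\|^{-2}).$$
For bounded $V$ in this region, $Z-V\to0$ and $W-\ell_f(V)\to0$ as $n\to\infty$.

Let $V^+,W^+$ be the coordinates of the $g_n$-image of a point with coordinates $V,W$. By (2),
$$e^{-\varepsilon V^+}=e^{-\varepsilon(V+1)}\Big(1-(e^\varepsilon-1)e^{\varepsilon V}\big(\beta/Z+O(|Z|^{-2})\big)\Big).$$
Hence
$$V^+=V+1+\beta Q'(V)(1+O(\varepsilon))+O(\|V\|^{-2}).$$
Fix $R\ge100$ so large that on $G(R,\frac12)$ formula (2) applies, $|V^+-V-1|\le\frac12$, and
$$|W-V|\le\|V\|/20.\tag{4}$$

Suppose $V\in G(R,\frac12)$ and $W\in G(2R,\frac14)$. By (4), $\|V\|>1.9R$ and $\operatorname{ht}V>-\frac{5}{16}\|V\|$. So the disc of radius 2 about $V$, which contains $V^+$, lies in $G(R,\frac12)$. Taylor's formula for $Q$ now gives
$$W^+=W+1+O(\|V\|^{-2}+|\varepsilon|^2).\tag{5}$$

**Shadowing.** Let $V_j,W_j$ be the coordinates along a $g_n$-orbit, with $V_0\in G(R,\frac12)$. Suppose $l\le2|T|$ and $W_0+j\in G(\delta,\frac18)$ for $0\le j\le l$. If $\delta$ and $|T|$ are large, then
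$$V_j\in G(R,\tfrac12),\qquad\|W_j-W_0-j\|\le C(\delta^{-1}+|T|^{-1})\qquad(0\le j\le l).\tag{6}$$

Indeed, at most four points of $T\mathbb Z$ occur as a nearest point to some $W_0+j$. Hence $\sum_j\|W_0+j\|^{-2}=O(1/\delta)$. Also $l|\varepsilon|^2=O(1/|T|)$. As long as the error in (6) is at most 1, we have $W_j\in G(2R,\frac14)$ and $\|V_j\|\ge\frac12\|W_0+j\|$. Summing (5) proves (6) by induction.

**Proof of (b).** Take a point of $\Sigma_M$ and put $\iota=-Z/Z_\varepsilon$. For large $n$ we have $|\arg\iota|\le\pi/3$. The number
$$-\varepsilon V=\operatorname{Log}(1+\iota)=\int_0^1\frac{ds}{s+1/\iota}$$
lies in the same sector, so $\operatorname{ht}V\ge\|V\|/2$. Also, for large $n$,
$$\operatorname{ht}V\ge|\varepsilon|^{-1}\log(1+|\iota|/2)\ge M/4.$$
Thus, for $M$ large, $V\in G(R,\frac12)$ and $\operatorname{ht}W\ge M/5$.

Since $\operatorname{ht}(W+j)$ increases with $j$, we can apply (6) with $l=N$ and $\delta=M/6$. After $N$ iterates, $\operatorname{ht}W$ has increased by at least
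$$-N\operatorname{Im}T/|T|-C(6/M+1/|T|).$$
This exceeds $\frac12\operatorname{Im}\tau$ if $M$ is large in terms of $\tau$, and $n$ is large. Repeating the argument gives $\operatorname{ht}W\to\infty$, hence $Z\to\infty$. So the orbit converges to the attracting point $x(f_n)$.

**Proof of (a).** Fix a large multiple $L$ of 3. Write $o_L$ for errors that tend to 0 when first $n\to\infty$ and then $L\to\infty$.

We have $g^L(q)=\zeta(Z^\flat)$ with $Z^\flat\sim L$. Consider the orbit $z_j=g_n^{L+j}(q_n)$ for $0\le j\le l=N-2L$. Then $V_0\to Z^\flat$ and $W_0=\phi_f(q)+L+o_L$.

The heights of the points $W_0+j$ are bounded independently of $L$. The numbers $\operatorname{Re}((W_0+j)|T|/T)$ increase from $L+O(1)$ to $|T|-L+O(1)$. So (6) applies with $\delta=L/2$ and gives
$$W_l\equiv\phi_f(q)+\tau-L+o_L\pmod T.$$
By (4), $V_l$ has a representative within $L/10$ of $-L$. Pass to a subsequence along which it converges, to $Z^\sharp\in S^-$. Then $z_l^{-3}\to Z^\sharp$ and
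$$\Phi_f(Z^\sharp)=\phi_f(q)+\tau-L+o_L.\tag{7}$$

It remains to identify the cube root. By (4) and (6), the representatives of $V_j$ nearest to $W_0+j$ lie in the strip $0<\operatorname{Re}(V/T)<1$. There
$$Z=2iZ_\varepsilon\,e^{-\pi iV/T}\sin(\pi V/T),$$
and the sine has positive real part. Thus
$$\vartheta(V)=\operatorname{Arg}(2iZ_\varepsilon)-\pi\operatorname{Re}(V/T)+\operatorname{Arg}\sin(\pi V/T)$$
is a continuous argument of $Z$ on the strip. It changes little from $V_j$ to $V_{j+1}$, because $d\log Z/dV=O(\|V\|^{-1}+|\varepsilon|)$. Moreover,
$$\vartheta(V_0)\to\operatorname{Arg}Z^\flat,\qquad\vartheta(V_l)\to-\pi+\operatorname{Arg}(-Z^\sharp).$$

Since $z_{j+1}/(\omega z_j)$ is close to 1, induction gives $\arg z_j\equiv2\pi j/3-\vartheta(V_j)/3 \pmod{2\pi}$. As $l\equiv2\pmod3$, it follows that $z_l\to\zeta(Z^\sharp)$. By (7),
$$g_n^N(q_n)=g_n^L(z_l)\longrightarrow\psi_f(\Phi_f(Z^\sharp)+L)=\psi_f(\phi_f(q)+\tau+o_L).$$
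This argument applies within any subsequence. Letting $L\to\infty$ proves (a). ∎

### 4.3 Good points

Fix $\tau$ with $\operatorname{Im}\tau>0$, and take $M$ from Proposition 3(b). By §4.1 there is $M'$ such that $\psi_f(w)\in\operatorname{int}\Sigma_M$ whenever $f\in\mathcal Q$, $|\operatorname{Re}w|\le2$ and $\operatorname{Im}w>M'$.

Put $E_f(u)=h_f(u+\tau)$. Call $u$ *$f$-good* if, for some $j\ge0$, the iterate $E_f^j(u)$ is defined and has imaginary part greater than $M'$. This is an open condition on $(f,u)\in\mathcal Q\times\mathbb C$. It is invariant under $u\mapsto u\pm3$.

**Corollary 4.** *Suppose $f_n\to f$ with phase $\tau$, $q_n\to q\in\mathcal B_f$, and $\phi_f(q)$ is $f$-good. Then $q_n$ is attracted to $x(f_n)$ for large $n$.*

*Proof.* Applying Proposition 3(a) $j$ times, we may assume that $u=\phi_f(q)$ has $\operatorname{Im}u>M'$. Choose $k\in\mathbb Z$ with $|\operatorname{Re}(u+\tau+3k)|\le2$. Apply (a) with the integers $N_n+3k$ and the phase $\tau+3k$. The limit lies in $\operatorname{int}\Sigma_M$, so (b) applies. ∎

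## 5. A pocket in the phase plane

In this section the map is $f_*$, and we omit it from the notation. Let $F=f_*^{3p}$, and let $B$ be the component of $\mathcal B$ containing $\zeta(S^+)$.

The component $B$ has period $3p$. Its cycle of components contains exactly one critical point, the simple point $c_1$. So $F:B\to B$ has degree two, with one critical point $c$. Put
$$\Lambda=\phi(c)+3\mathbb Z.$$
The function $\phi$ maps the postcritical points lying in $B$ into $\Lambda$. No repelling periodic point is postcritical.

By (C) and Carathéodory's theorem, $\partial B$ is a Jordan curve and $F|_{\partial B}$ is a covering with infinitely many periodic points. The backward orbit in $\overline B$ of any point of $\overline B$, under any iterate of $F$, accumulates on all of $\partial B$.

**Lemma 5.** *The curve $\partial B$ contains no regular analytic arc.*

*Proof.* Such an arc would contain an iterated preimage of $x_*$ in its interior. At that point, $B$ would contain a small sector of opening $0.9\pi$. Mapping forward, $B$ would contain a small sector of opening $0.8\pi$ at $x_*$. Since $0.8\pi>2\pi/3$, this sector contains points whose orbits converge along two different attracting directions. This contradicts $B\subset\mathcal B$. ∎

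The next proof adapts an argument of Eremenko and van Strien [ES].

**Lemma 6.** *Some repelling periodic point of $F$ on $\partial B$ has a non-real multiplier.*

*Proof.* Suppose all these multipliers are real. By (A), there is a repelling periodic point $y\in\partial B$. Let $F_1$ be an iterate of $F$ fixing $y$, with multiplier $\mu\in\mathbb R$. Let $\Psi$ be the entire linearizing map:
$$\Psi(0)=y,\qquad\Psi'(0)=1,\qquad\Psi(\mu s)=F_1(\Psi(s)).$$
Let $D$ be a small disc about 0 on which $\Psi$ is injective, and put $Y=D\cap\Psi^{-1}(\partial B)$.

The map $F|_{\partial B}$ is open. So if an iterate of $F$ is locally injective at a point of $\partial B$, its local inverse there preserves $\partial B$. In particular $\mu^{-1}Y\subset Y$.

Let $Y_0$ be the set of $s_0\in Y\setminus\{0\}$ with $F_1^m(\Psi(s_0))=y$ for some $m$. It is dense in $Y$. For any such $s_0$ and $m$, call
$$\alpha=(\Psi|_D)^{-1}\circ F_1^m\circ\Psi$$
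a *transition germ* at $s_0$. It satisfies $\alpha(s_0)=0$. Also $\alpha'(s_0)\ne0$, because $y$ is not postcritical.

For large $n$, the map $s\mapsto\alpha^{-1}(\mu^{-n}s)$ contracts a small closed disc about $s_0$ into itself and preserves $Y$. Its fixed point $s_n$ lies in $Y$, and $s_n\to s_0$. The point $\Psi(s_n)\in\partial B$ is a repelling fixed point of $F_1^{m+n}$ with multiplier $\mu^n\alpha'(s_n)$. So $\alpha'(s_n)$ is real, and in the limit $\alpha'(s_0)$ is real. This holds for every transition germ.

Fix one germ $\alpha$ at $s_0$. If $s\in Y_0\setminus\{s_0\}$ is near $s_0$, then $\alpha(s)\in Y_0$. Composing $\alpha$ with a transition germ at $\alpha(s)$ gives a transition germ at $s$. By the chain rule, $\alpha'(s)$ is real. By density, $\alpha'$ is real on $Y$ near $s_0$.

Suppose $\alpha'$ is not constant. Near a point of $Y$ where $\alpha''\ne0$, the curve $Y$ then lies in the regular analytic arc $\{\operatorname{Im}\alpha'=0\}$. This contradicts Lemma 5.

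So $\alpha$ is affine, and $\Psi\circ\alpha=F_1^m\circ\Psi$ on $\mathbb C$. The closed set $\Psi^{-1}(J)$ is then invariant under the group generated by $\alpha$ and $s\mapsto\mu s$. Since $\alpha(0)\ne0$, their commutator is a translation by some $b\ne0$. The group contains the translations by all $\mu^{-n}b$, and $\mu$ is real. Hence $\Psi^{-1}(J)$ is a union of lines parallel to $b$.

A component of $\Psi^{-1}(B)$ is therefore a strip or a half-plane, and $\Psi$ maps a boundary line into $\partial B$. This again contradicts Lemma 5. ∎

Let $\Omega$ be the component of $\psi^{-1}(\mathcal B)$ containing an upper half-plane. Then $\Omega+3=\Omega$ and $\psi(\Omega)\subset B$. Put
$$\Lambda'=\{w\in\Omega:h(w)\in\Lambda\}.$$

**Lemma 7.** *There are an accumulation point $\tilde y\in\mathbb C$ of $\Lambda'$ and an injective curve $\gamma:[0,\infty)\to\psi^{-1}(\mathbb C\setminus K)$ converging to $\tilde y$, along which a continuous argument of $\gamma-\tilde y$ tends to $+\infty$ or $-\infty$.*

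*Proof.* Take $y$ from Lemma 6, fixed by an iterate $F_1$ of $F$ with multiplier $\mu\notin\mathbb R$. The map $F_1$ permutes the rays landing at $y$ and preserves their cyclic order. It also preserves the germ at $y$ of the sector between them that contains $B$. So it fixes each ray.

In a linearizing coordinate, the tail of such a ray is invariant under multiplication by $\mu^{-1}$. Each fundamental segment changes the argument by the same amount, which is nonzero because $\mu\notin\mathbb R$. Thus the ray spirals infinitely often about $y$.

The entire function $\psi$ is unbounded, so $\Omega$ is not dense and $\partial\Omega$ is uncountable. Choose $w_1\in\partial\Omega$ with $\psi'(w_1)\ne0$. Then $\psi(w_1)\in\partial B$. Since $B$ is a Jordan domain, $w_1$ has a neighbourhood $O$ on which $\psi$ is injective and such that $\psi(O)\cap B$ is connected. It follows that $O\cap\psi^{-1}(B)\subset\Omega$.

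The preimages of $c$ in $B$ accumulate on all of $\partial B$. So $\Lambda'$ accumulates at every point of $O\cap\psi^{-1}(\partial B)$. Choose such a point $w_2$ with $F^j(\psi(w_2))=y$ for some $j$, and put $\tilde y=w_2+3j$.

Then $\Lambda'$ accumulates at $\tilde y$, and $\psi(\tilde y)=y$. Also $\psi'(\tilde y)\ne0$, since $y$ is not postcritical. Let $\gamma$ be the local lift at $\tilde y$ of the tail of the ray. ∎

The first two steps of the next proof are standard for horn maps; compare [BE, S2, Z].

**Lemma 8.** *Let $\operatorname{Im}\tau>0$ and $E(u)=h(u+\tau)$. There is a domain $\mathcal A_\tau\subset\Omega-\tau$, containing an upper half-plane, on which all iterates of $E$ are defined and $\operatorname{Im}E^j\to+\infty$, such that*
$$\Lambda\subset\mathcal A_\tau,\qquad\Lambda'\subset\mathcal A_\tau+\tau.$$

*Proof.* **Step 1: $h:\Omega\setminus\Lambda'\to\mathbb C\setminus\Lambda$ is a covering.** Let $D\subset\mathbb C\setminus\Lambda$ be a disc, and let $w\in\Omega$ with $u=h(w)\in D$. It suffices to construct an inverse branch of $h$ on $D$ sending $u$ to $w$.

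For large $j$, the map $\phi$ has an inverse branch from $D+3j$ into an attracting petal, sending $u+3j$ to $F^j(\psi(w))$. Its image avoids the postcritical set. Lifting by $F^j$ gives $\chi_0:D\to B$ with $\phi\circ\chi_0=\mathrm{id}$ and $\chi_0(u)=\psi(w)$. The image of $\chi_0$ also avoids the postcritical set.

Let $\chi_j$ be the lift of $\chi_0$ by $F^j$ with $\chi_j(u)=\psi(w-3j)$. These maps take values in $K$, and $\chi_j(u)\to x_*\in\partial K$. By Montel's theorem and the open mapping theorem, $\chi_j\to x_*$ locally uniformly.

Each backward orbit $(\chi_j(u'))_j$ thus converges along a repelling direction. By connectedness, this direction is the same for all $u'\in D$. On any relatively compact subdisc containing $u$, the required branch is therefore $\Phi\circ\zeta^{-1}\circ\chi_j+3j$ for large $j$. These branches agree where they overlap.

**Step 2: the basin contains $\Lambda$.** Under $u\mapsto e^{2\pi iu/3}$, the map $E|_{\Omega-\tau}$ descends to a map $\hat E$. By (3), it extends to $0$ with $\hat E(0)=0$ and $\hat E'(0)=e^{2\pi i\tau/3}$. The set $\Lambda$ projects to a single point $\nu\ne0$. By Step 1, $\hat E$ is a connected covering over $\mathbb C\setminus\{0,\nu\}$. Let $\hat A$ be the immediate basin of the attracting point 0.

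Suppose $\nu\notin\hat A$. Let $D_0$ be a small disc about 0, and let $D_{j+1}$ be the component of $\hat E^{-1}(D_j)$ containing 0. Inductively, $\hat E:D_{j+1}\setminus\{0\}\to D_j\setminus\{0\}$ is a covering of a punctured simply connected domain, and a small loop about 0 lifts to a loop. So it is an isomorphism.

We obtain univalent maps $\hat E^{-j}:D_0\to\mathbb C\setminus\{\nu\}$ fixing 0, whose derivatives at 0 tend to infinity. This contradicts Koebe's one-quarter theorem. So $\nu\in\hat A$.

**Step 3.** Choose a Jordan domain $D'\subset\hat A$ containing $0$ and $\nu$. The map $\pi_1(D'\setminus\{0,\nu\})\to\pi_1(\mathbb C\setminus\{0,\nu\})$ is onto, so $\hat E^{-1}(D')$ is connected. It contains 0, so it lies in $\hat A$. In particular $\hat E^{-1}(\nu)\subset\hat A$.

Let $\mathcal A_\tau$ be the full preimage of $\hat A\setminus\{0\}$ under $u\mapsto e^{2\pi iu/3}$. It is connected because $\hat A$ is a connected neighbourhood of 0, and it has the stated properties. ∎

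**Proposition 9.** *There are $\tau_0$ with $\operatorname{Im}\tau_0>0$, a point $u_0\in\mathcal A_{\tau_0}$, and a bounded Jordan domain $\Delta\ni\tau_0$, such that*
$$\psi(u_0+\tau)\notin K\qquad\text{for all }\tau\in\partial\Delta\text{ with }\operatorname{Im}\tau\ge0.$$

*Proof.* Take $\gamma$ and $\tilde y$ from Lemma 7, and consider the horizontal line through $\tilde y$. Since $\gamma$ spirals, it has a subarc $\gamma_1$ whose endpoints lie on this line, on opposite sides of $\tilde y$, and whose interior lies above the line. Together with the segment between its endpoints, $\gamma_1$ bounds a Jordan domain $\Delta_0$. For some $\rho_0>0$,
$$\{w:|w-\tilde y|<\rho_0,\ \operatorname{Im}w>\operatorname{Im}\tilde y\}\subset\Delta_0.$$

Next choose a subarc $\gamma_2$ of $\gamma$, within distance less than $\rho_0$ of $\tilde y$, that makes exactly one turn and has both endpoints vertically above $\tilde y$. Let $\Upsilon$ be the vertical segment joining these endpoints. Then $\Upsilon\subset\Delta_0$, and
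$$\eta=\min_{w\in\Upsilon}\operatorname{Im}(w-\tilde y)>0.$$
The closed curve $\gamma_2\cup\Upsilon$ has winding number $\pm1$ about $\tilde y$.

Put $\tau_0=i\eta/2$. By Lemmas 7 and 8, the domain $\mathcal A_{\tau_0}+\tau_0$ is unbounded and accumulates at $\tilde y$. So it meets $\gamma_2\cup\Upsilon$. It lies in $\Omega$, so it misses $\gamma_2$. Hence it contains a point $w_0\in\Upsilon$.

Put $u_0=w_0-\tau_0$ and $\Delta=\Delta_0-u_0$. Then $\tau_0\in\Delta$. The straight part of $\partial\Delta$ has imaginary part at most $-\eta/2$. The rest of $\partial\Delta$ is $\gamma_1-u_0$, and $\psi(\gamma_1)$ misses $K$. ∎

## 6. Proof of the Theorem

Fix $\tau_0,u_0,\Delta$ from Proposition 9. The constant $M$ and the word "good" now refer to the phase $\tau_0$. Throughout, $N$ denotes a large integer with $N\equiv2\pmod3$.

Choose a path $\Gamma\subset\mathcal A_{\tau_0}$ starting at $u_0$, made of a compact arc followed by an upward vertical half-line. All points of $\Gamma\cup\Lambda$ are $f_*$-good. Points with imaginary part greater than $M'$ are good for every $f$. By compactness there is $\rho>0$ such that, for all $f\in\mathcal Q$ near $f_*$:

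- **(P1)** Every $u$ within distance $\rho$ of $(\Gamma+3\mathbb Z)\cup\Lambda$ is $f$-good.
- **(P2)** If $u$ is within distance $\rho$ of $u_0+3\mathbb Z$, and $\tau\in\partial\Delta$ has $\operatorname{Im}\tau\ge0$, then $\psi_f(u+\tau)\notin K(f)$.

### Step 1. Local parameters

Near $\hat f_*$, redefine $r_i$ for $i\in I$ to be the $z$-coordinate of $f^{k_i}(c_i)$. This does not change the set $\{r=0\}$. By (E), choose a neighbourhood $U$ of $\hat f_*$ in $\mathcal X$ such that $\Pi=(\lambda,r):U\to U'$ is proper, open, and onto a polydisc about $(\omega,0)$. From now on $\Pi$ means this restriction.

Take $U$ so small that:

- the points $c_i$, $i\in I'$, are attracted to attracting cycles in $\mathbb C$ throughout $U$;
- on $U\cap\{\lambda=\omega\}$, properties (P1) and (P2) hold;
- on $U\cap\{\lambda=\omega\}$, a fixed iterate of $c_1$ lies in $\mathcal B_f$ and has a good $\phi_f$-value.

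The last condition can be met because, at $f_*$, an iterate of $c_1$ lies in $B$ with $\phi$-value in $\Lambda$.

**Lifting principle.** *Let $A\subset U'$ be connected, and suppose that all maps in $\Pi^{-1}(A)$ are hyperbolic. If one of them is in $H$, then every point of $A$ has a preimage in $H$.*

Indeed, the points in $H$ form an open and closed subset of $\Pi^{-1}(A)$, and $\Pi:\Pi^{-1}(A)\to A$ is an open and closed map.

Apply this to the convex set $\{(\lambda,0)\in U':|\lambda|<1\}$. By (1) and Lemma 2,
$$\text{every }(\lambda,0)\in U'\text{ with }|\lambda|<1\text{ has a preimage in }H.\tag{8}$$

### Step 2. A path for the second critical orbit

Let $m$ be a large positive multiple of 3, and let $\beta_*=\beta(f_*)$. For $u\in\Gamma+m$, put
$$t(u)=\zeta(u+\beta_*\log u).$$
The point $u+\beta_*\log u$ lies in $S^+$, and $|t(u)|\asymp|u|^{-1/3}$ is uniformly small.

Suppose $\Pi(\hat f)=(\omega,t(u),0,\dots,0)$. By (E), $|\beta(f)-\beta_*|=O(|u|^{-a/3})$. Hence
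$$\phi_f(f^{k_2}(c_2))=u+(\beta_*-\beta(f))\log u+o(1)=u+o(1),\tag{9}$$
uniformly in $u\in\Gamma+m$ as $m\to\infty$. Fix $m$ so that the error is less than $\rho$. Put $t_0=t(u_0+m)$ and
$$A_1=\{0\}\cup\{(t(u),0,\dots,0):u\in\Gamma+m\}\subset\mathbb C^{d-2}.$$

For small $s\in(0,|t_0|)$, let $A_2\subset\mathbb C^{d-2}$ be the set of $r$ such that
$$|r_2-t_0|\le s,\qquad |r_i|\le s\quad(i\ge3),\qquad r_i\in\Sigma_M\cup\{0\}\quad(i\in I\setminus\{2\}).$$
This set has nonempty interior. By properness and continuity, we can fix $s$ so small that on $\Pi^{-1}(\{\omega\}\times A_2)$,
$$f^{k_2}(c_2)\in\mathcal B_f,\qquad|\phi_f(f^{k_2}(c_2))-u_0-m|<\rho.\tag{10}$$
The set $A=A_1\cup A_2$ is compact and connected, and it contains 0.

### Step 3. Maps in $H$ with phase $\tau_0$

Define
$$\lambda_N(\tau)=\omega\exp\frac{2\pi i}{3(N-\tau)}.$$
A map with multiplier $\lambda_N(\tau)$ has $T=N-\tau$. Note that $|\lambda_N(\tau_0)|<1$.

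**Claim.** *For large $N$ and every $\hat f\in\Pi^{-1}(\{\lambda_N(\tau_0)\}\times A)$, the points $c_1$ and $c_i$, $i\in I$, are attracted to the cycle of $x$. In particular $f$ is hyperbolic.*

Suppose not. By properness, there are counterexamples $\hat f_n$ with $N_n\to\infty$ that converge to some $\hat f\in\Pi^{-1}(\{\omega\}\times A)$. Then $f_n\to f$ with phase $\tau_0$. For large $n$ we have the following.

- The point $c_1$ is attracted, by Corollary 4 and the choice of $U$.
- Each $c_i$ with $i\in I\setminus\{2\}$ is attracted by Proposition 3(b), since $r_i\in\Sigma_M\cup\{0\}$.
- If $r_2(\hat f)\ne0$, then $\phi_f(f^{k_2}(c_2))$ is good, by (9) or (10) together with (P1). So $c_2$ is attracted, by Corollary 4.
- If $r_2(\hat f)=0$, then $r_2(\hat f_n)$ is either $0$ or $t(u_n)$, with $u_n$ far up the vertical half-line. So $r_2(\hat f_n)\in\Sigma_M\cup\{0\}$, and $c_2$ is attracted by Proposition 3(b).

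This contradiction proves the Claim.

Now fix any $r\in A_2$. By (8), the Claim and the lifting principle, for each large $N$ there is a marked map $\hat f_N$ with
$$f_N\in H,\qquad\Pi(\hat f_N)=(\lambda_N(\tau_0),r).$$
Along a subsequence, to which we now restrict the $\hat f_N$, they converge to a point $\hat f_0\in\Pi^{-1}(\omega,r)$. The map $f_0$ is parabolic, so $f_0\in\partial H$. Let $S$ be the set of all maps $f_0$ obtained in this way.

### Step 4. Near $f_0$, we have $|\lambda|\le1$ on $\overline{H_{\rm rat}}$

In Steps 4 and 5 we count $\infty$ among the attracting cycles and critical points.

Every critical orbit of $f_0$ converges to an attracting cycle or to the cycle of $x(f_0)$. By (A), the latter is the only indifferent cycle of $f_0$.

By the Claim, the attracting cycles of $f_N$ for large $N$ are the continuations of those of $f_0$, together with the cycle of $x(f_N)$. The list of periods of the attracting cycles is constant on $H_{\rm rat}$. So every $f\in H_{\rm rat}$ near $f_0$ has exactly one attracting cycle besides the continuations of those of $f_0$, and this extra cycle has period $p$.

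As $f\to f_0$, any limit of the extra cycle is a non-repelling cycle of $f_0$. It cannot be attracting, since the extra cycle would then be its continuation. So it is the cycle of $x(f_0)$.

Since $\omega\ne1$, the only fixed point of $f^p$ near $x(f_0)$ is $x(f)$. Hence the extra cycle is that of $x(f)$, and $|\lambda(f)|<1$. Passing to the closure proves the assertion.

### Step 5. The walls

For large $N$, the set $D_N=\lambda_N(\Delta)$ is a Jordan domain. It contains $\lambda_N(\tau_0)$, and its closure omits $\omega$.

**Claim.** *There is a neighbourhood $\mathcal U$ of $f_0$ in $\mathrm{Rat}_d$ such that, for all large $N$,*
$$\lambda(f)\notin\partial D_N\qquad\text{for every }f\in\mathcal U\cap\overline{H_{\rm rat}}.\tag{11}$$

Otherwise there are maps $\tilde f_n\in\overline{H_{\rm rat}}$ converging to $f_0$ with some phase $\tau\in\partial\Delta$. Step 4 gives $\operatorname{Im}\tau\ge0$.

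Choose critical points $\tilde c_n$ of $\tilde f_n$ converging to the critical point $c_2$ of $f_0$. By Proposition 3(a),
$$\tilde f_n^{\,pN_n+k_2}(\tilde c_n)\longrightarrow\psi_{f_0}\big(\phi_{f_0}(f_0^{k_2}(c_2))+\tau\big).$$
By (10) and (P2), this limit lies in the basin of infinity of $f_0$.

So, for large $n$, the attracting fixed point of $\tilde f_n$ near $\infty$ attracts $\tilde c_n$ as well as the $d-1$ critical points near $\infty$. Having a cycle that attracts at least $d$ critical points is an open condition, so some map in $H_{\rm rat}$ has such a cycle.

But the numbers of critical points attracted by the various cycles are constant on $H_{\rm rat}$. For maps in $H$ they are all at most $d-1$. This contradiction proves (11).

### Step 6. Failure of local connectivity

For large $N$, the straight segment in $\mathcal P_d$ from $f_N$ to $f_0$ lies in $\mathcal U$. Along it, $\lambda$ starts in $D_N$ and ends outside $\overline{D_N}$. By (11), the first point of the segment with $\lambda\in\partial D_N$ is not in $\overline H$. So an earlier point $f_N^\circ$ lies on $\partial H$. Thus
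$$f_N^\circ\in\partial H,\qquad\lambda(f_N^\circ)\in D_N,\qquad f_N^\circ\to f_0.$$

Let $\mathcal Y$ be any set with $\partial H\subset\mathcal Y\subset\overline{H_{\rm rat}}$. All four sets in the Theorem are of this kind, since the maps in $\partial H$ are not hyperbolic.

Let $\mathcal C\subset\mathcal Y\cap\mathcal U$ be connected and contain $f_0$. Then $\lambda(\mathcal C)$ is connected, contains $\omega$, and misses $\partial D_N$ by (11). So it misses $D_N$. Hence $\mathcal C$ contains no $f_N^\circ$ with $N$ large, and $\mathcal C$ is not a neighbourhood of $f_0$ in $\mathcal Y$.

Therefore $\mathcal Y$ is not locally connected at $f_0$.

### Step 7. Dimension

Let $\hat S\subset U$ be the set of the marked maps $\hat f_0$ from Step 3. Then $\Pi(\hat S)=\{\omega\}\times A_2$, which has Hausdorff dimension $2d-4$. Since $\Pi$ is locally Lipschitz, $\hat S$ has dimension at least $2d-4$.

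The set $\hat S$ lies in the analytic hypersurface $\{\lambda=\omega\}\subset U$, of complex dimension $d-2$. The projection $\hat f\mapsto f$ is finite-to-one. So, outside a countable union of analytic sets of complex dimension at most $d-3$, the hypersurface is smooth and the projection restricted to it is an immersion. There the projection is locally bi-Lipschitz.

The exceptional set has Hausdorff dimension at most $2d-6$. Hence $S$ has Hausdorff dimension at least $2d-4$. This completes the proof of the Theorem. ∎

## References

- [B] K. Bromberg, *The space of Kleinian punctured torus groups is not locally connected*, Duke Math. J. 156 (2011).
- [BE] X. Buff, A. Epstein, *A parabolic Pommerenke–Levin–Yoccoz inequality*, Fund. Math. 172 (2002).
- [C] E. M. Chirka, *Complex Analytic Sets*, Kluwer, 1989.
- [CWY] J. Cao, X. Wang, Y. Yin, *Boundaries of capture hyperbolic components*, arXiv:2206.07462.
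- [DH] A. Douady, J. H. Hubbard, *Étude dynamique des polynômes complexes*, Publ. Math. d'Orsay, 1984–85.
- [ES] A. Eremenko, S. van Strien, *Rational maps with real multipliers*, Trans. Amer. Math. Soc. 363 (2011).
- [GWW] Y. Gao, X. Wang, Y. Wang, *Boundaries of the bounded hyperbolic components of polynomials*, arXiv:2504.16496.
- [I] H. Inou, *Combinatorics and topology of straightening maps II: discontinuity*, arXiv:0903.4289.
- [La] P. Lavaurs, *Systèmes dynamiques holomorphes: explosion de points périodiques paraboliques*, thesis, Orsay, 1989.
- [Lu] Y. Luo, *On geometrically finite degenerations I: boundaries of main hyperbolic components*, arXiv:2101.07880.
- [M1] J. Milnor, *Dynamics in One Complex Variable*, 3rd ed., Princeton University Press, 2006.
- [M2] J. Milnor, *Hyperbolic components* (with an appendix by A. Poirier), Contemp. Math. 573 (2012); arXiv:1205.2668.
- [M3] J. Milnor, *Hyperbolic component boundaries: nasty or nice?*, lecture slides, Stony Brook, April 2, 2014.
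- [M4] J. Milnor, *Hyperbolic component boundaries*, lecture slides, Gyeongju, August 23, 2014.
- [S1] M. Shishikura, *The Hausdorff dimension of the boundary of the Mandelbrot set and Julia sets*, Ann. of Math. 147 (1998).
- [S2] M. Shishikura, *Bifurcation of parabolic fixed points*, in *The Mandelbrot Set, Theme and Variations*, LMS Lecture Note Series 274, 2000.
- [W] Y. Wang, *Local connectivity of the filled Julia set bundle over the Mandelbrot set*, arXiv:2610.11793.
- [Z] R. Zhang, *Parabolic implosion in the parameter space of cubic polynomials*, arXiv:2508.16430.
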